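\documentclass{article}

\usepackage{amsfonts,amssymb,amsmath}

\begin{document}

\title{Classification of $G_2$ Holonomy Cones over Nearly K\"ahler Manifolds of Cohomogeneity One}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
A complete simply connected nearly K\"ahler six-manifold with at least five independent Killing fields is shown to be one of the four homogeneous spaces or one of the two inhomogeneous examples of Foscolo and Haskins. This proves their conjecture on nearly K\"ahler structures of cohomogeneity one and classifies the $G_2$ holonomy cones with this amount of symmetry.
\end{abstract}


\section{Introduction}

This article is devoted to the cones with holonomy group $G_2$. Many constructions of complete $G_2$ metrics start from a cone and resolve its vertex. The metrics of Bryant and Salamon \cite{BS} arise in this way, and so do the families obtained from the cone over $S^3\times S^3$ and its quotients by Bazaikin and Bogoyavlenskaya \cite{BB} and by Foscolo, Haskins and Nordstr\"om \cite{FHN1,FHN2}. The cones are also the models of isolated singularities of compact $G_2$ spaces. It is therefore a basic problem to find out which cones exist.

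Let $M$ be a six-manifold with an $SU(3)$-structure $(\omega,\Omega)$, metric $g$ and almost complex structure $J$. On the cone $\overline{M}=\mathbb{R}_+\times M$ with the metric $d\rho^2+\rho^2g$ there is the $G_2$-structure
$$
\Psi=\rho^2d\rho\wedge\omega+\rho^3\,\mathrm{Re}\,\Omega .
$$
It is parallel if and only if
$$
d\omega=3\,\mathrm{Re}\,\Omega,\qquad d\,\mathrm{Im}\,\Omega=-2\,\omega\wedge\omega. \eqno(1)
$$
In this case $M$ is called (strictly) {\it nearly K\"ahler}. Then $\mathrm{Ric}=5g$, so a complete $M$ is compact and has finite fundamental group.

Butruille \cite{But} proved that there are exactly four simply connected homogeneous nearly K\"ahler six-manifolds: $S^6$, $S^3\times S^3$, $\mathbb{C}P^3$ and the flag manifold $SU(3)/T^2$. The next case is that of cohomogeneity one, in which the generic orbits are hypersurfaces. Podest\`a and Spiro \cite{PS1,PS2} showed that the group $SU(3)$ gives only the round sphere, and they reduced the case of $SU(2)\times SU(2)$ to ordinary differential equations. Foscolo and Haskins \cite{FH} proved that each of $S^6$ and $S^3\times S^3$ carries an inhomogeneous nearly K\"ahler structure invariant under a cohomogeneity one action of $SU(2)\times SU(2)$. On the basis of numerical experiments they conjectured that these two are the only inhomogeneous simply connected examples of cohomogeneity one. In particular, there should be no such structure on $S^2\times S^4$ and only the homogeneous one on $\mathbb{C}P^3$. As far as we know, this conjecture has remained open.

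We prove the conjecture here. The main idea is to rewrite the equations of \cite{FH} as
$$
\ddot x+2z\dot x+x=0,\qquad \dot z=-\frac{1-z^2}{3}-\frac43\,\frac{(x+z\dot x)^2}{1-x^2+\dot x^2},
$$
and to take the polar angle in the plane $(x,\dot x)$ as the independent variable. The resulting planar system preserves an order, in the sense of Kamke \cite{Kam}. It follows that a compact solution is determined by its singular orbits and by the number of zeros of $\dot x$. A comparison with Legendre polynomials shows that this number is at most one. The Legendre equation, as the linearization at the sine-cone, and the counting of zeros appear in \cite{FH}, where they serve to prove existence. Our proof uses no numerical computation.

The group $SU(2)\times T^2$ also acts with cohomogeneity one on the homogeneous $S^3\times S^3$ (compare \cite{AT}). We therefore derive the list of possible groups afresh and treat this group too. The main result is the following theorem.

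\vskip0.2cm

{\bf Theorem.} {\it Let $M$ be a complete simply connected nearly K\"ahler six-manifold whose isometry group has dimension at least five. This holds, in particular, if $M$ has cohomogeneity one. Then $M$ is isometric to one of the following six manifolds: the homogeneous $S^6$, $S^3\times S^3$, $\mathbb{C}P^3$, $SU(3)/T^2$, or the inhomogeneous $S^6$ or $S^3\times S^3$ of Foscolo and Haskins.

In particular, $S^2\times S^4$ has no nearly K\"ahler metric of cohomogeneity one, the only such metric on $\mathbb{C}P^3$ is the homogeneous one, and each of $S^6$ and $S^3\times S^3$ has exactly one that is inhomogeneous.}

\vskip0.2cm

{\bf Corollary.} {\it There are exactly five cones with holonomy group $G_2$ whose base is compact and simply connected and has an isometry group of dimension at least five. Two of them are cones over $S^3\times S^3$.

If a compact group of dimension at least five acts effectively by isometries on a complete asymptotically conical $G_2$-manifold, then the base of the asymptotic cone is finitely covered by one of the six manifolds of the Theorem.}

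\vskip0.2cm

Apart from standard facts, the proof uses two published results, both stated above: Butruille's classification and the existence of the two examples of \cite{FH}.


\section{$G_2$-structure on the cone over a manifold of cohomogeneity one}

Throughout, $M$ is compact, simply connected and nearly K\"ahler, and $G$ is a compact connected group acting on $M$ with finite kernel and preserving $(\omega,\Omega)$. We use three general facts.

First, Einstein metrics are real analytic \cite{DK}. Hence two such manifolds $M$ that contain isometric open sets are isometric \cite[Ch.~VI, \S 6]{KN}.

Second, $M$ has no four-dimensional almost complex submanifold. Indeed, $\Omega$ would restrict to zero on it and $\omega\wedge\omega$ would not, contrary to (1).

Third, if $G$ has cohomogeneity one, then $M/G$ is an interval and there are no exceptional orbits, because $M$ is simply connected (see, for example, \cite{GWZ}). There is then a unit speed geodesic $\gamma:[0,t_1]\to M$ that is orthogonal to the orbits and meets each of them once. Its interior points have a common isotropy group $K$. The isotropy groups $H_\pm$ of its endpoints contain $K$, and $H_\pm/K$ are spheres of positive dimension.

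Let $\xi^1,\xi^2,\xi^3$ be a basis of ${\bf su}(2)$ with $[\xi^i,\xi^{i+1}]=2\xi^{i+2}$. The dual left-invariant forms satisfy $d\eta_i=-2\eta_{i+1}\wedge\eta_{i+2}$. A tilde refers to a second copy of ${\bf su}(2)$. In ${\bf su}(2)\oplus{\bf su}(2)$ we put $Y_0=\xi^1+\tilde\xi^1$ and $\mathfrak{m}=\mathrm{span}(\xi^2,\xi^3,\tilde\xi^2,\tilde\xi^3)$.

\vskip0.2cm

{\bf Lemma 1.} {\it If $\dim G\geq5$ and $G$ is not transitive, then $G$ has cohomogeneity one, and one of the following cases occurs. Here $\mathfrak{h}$ denotes the Lie algebra of either of the groups $H_\pm$.

(a) $\mathfrak{g}={\bf su}(3)$, and $\mathfrak{k}$ is the standard ${\bf su}(2)$.

(b) $\mathfrak{g}={\bf su}(2)\oplus{\bf su}(2)$, $\mathfrak{k}=\mathbb{R}(\xi^1-\tilde\xi^1)$ and $\dim(\mathfrak{h}\cap\mathfrak{m})=2$.

(c) $\mathfrak{g}={\bf su}(2)\oplus\mathbb{R}^2$, $\mathfrak{k}=0$, and $\mathfrak{h}$ is a line not contained in ${\bf su}(2)$.}

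\vskip0.2cm

{\bf Proof}. We may assume that the action is effective. A principal isotropy group $K\subset SU(3)$ acts trivially on the normal space of the orbit. This space is not a complex line, by the second fact above. If its dimension is at least two, it therefore spans at least a complex plane, so that $K$ is trivial and $\dim G\leq4$. Thus the cohomogeneity is one, $K\subset SU(2)$, and $\mathfrak{g}/\mathfrak{k}=\mathbb{R}\oplus\mathbb{C}^2$ as a $K$-module.

Suppose that $\dim K>0$, so that $\dim G$ is $6$ or $8$. A circle in $K$ has a two-dimensional centralizer in $\mathfrak{g}$, so the rank of $G$ is at most two. Hence $\mathfrak{g}$ is ${\bf su}(2)\oplus{\bf su}(2)$ or ${\bf su}(3)$. The module $\mathfrak{g}/\mathfrak{k}$ then determines $\mathfrak{k}$ up to conjugation, as stated.

In case (b), $\mathfrak{h}$ is the sum of its intersections with $\mathfrak{k}\oplus\mathbb{R}Y_0$ and with $\mathfrak{m}$, and the second intersection has even dimension. If it is all of $\mathfrak{m}$, then $\mathfrak{h}=\mathfrak{g}$ and $G/K$ is a sphere. This is impossible, since $G/K$ is covered by $S^2\times S^3$. If it is zero, the singular orbit is four-dimensional. Its normal plane is then the fixed subspace of $\mathfrak{k}$ and is $J$-invariant, which is also impossible.

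Suppose that $K$ is finite. Then $\dim G=5$, so the centre of $\mathfrak{g}$ has dimension $2$ or $5$. Each $\mathfrak{h}$ is a line or is isomorphic to ${\bf su}(2)$. Let $G_1$ be the closed subgroup generated by $[G,G]$, $H_-$ and $H_+$. The formula $a\gamma(t)\mapsto aG_1$ defines a map from $M$ to the torus $G/G_1$. The image of the induced map of fundamental groups has finite index, as one sees by restricting to an orbit. So this torus is a point, and the projections of the two algebras $\mathfrak{h}$ span the centre. This gives (c). The Lemma is proved.

\vskip0.2cm

Let $K_0$ be the identity component of $K$ and let $N=G/K_0$. We pull the structure back to $(0,t_1)\times N$ by the local diffeomorphism $(t,aK_0)\mapsto a\gamma(t)$. As in \cite{CS,FIMU}, it takes the form
$$
\omega=\alpha\wedge dt+\sigma_1,\qquad \Omega=(\sigma_2+i\sigma_3)\wedge(\alpha+i\,dt).
$$
Here $\alpha$ is a unit invariant $1$-form on $N$ depending on $t$. The $\sigma_i$ are invariant $2$-forms that annihilate the vector dual to $\alpha$ and satisfy $\sigma_i\wedge\sigma_j=\delta_{ij}\sigma_1^2$, $\sigma_1^2\neq0$. Let $d$ now denote the differential on $N$, and let a prime denote $d/dt$. Equations (1) become
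$$
\begin{array}{ll}
d\sigma_1=3\alpha\wedge\sigma_2, & d(\alpha\wedge\sigma_3)=-2\sigma_1^2,\\[1mm]
\sigma_1'=-3\sigma_3-d\alpha,\quad & (\alpha\wedge\sigma_3)'=4\alpha\wedge\sigma_1+d\sigma_2 .
\end{array}\eqno(2)
$$

In each case of Lemma 1 we introduce an invariant $1$-form $\eta$ and a space $V$ of invariant $2$-forms. The space $V$ carries an inner product, defined by $\sigma\wedge\tau=\langle\sigma,\tau\rangle\,\mathrm{vol}$ for a fixed $4$-form vol. We write $|\sigma|^2=\langle\sigma,\sigma\rangle$, although the inner product may be indefinite. There are an element $\kappa\in V$ and a skew operator $I$ on $V$ such that
$$
d\eta=-2\kappa,\qquad d\sigma=3\eta\wedge I\sigma\quad(\sigma\in V).
$$

Case (b). Put $\eta=\frac23(\eta_1+\tilde\eta_1)$, and let $V$ be spanned by
$$
\omega_0=\tfrac23(\eta_2\wedge\eta_3-\tilde\eta_2\wedge\tilde\eta_3),\qquad
\kappa=\omega_1=\tfrac23(\eta_2\wedge\eta_3+\tilde\eta_2\wedge\tilde\eta_3),
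$$
and by the real and imaginary parts of $\omega_2+i\omega_3=\frac23(\eta_2+i\eta_3)\wedge(\tilde\eta_2+i\tilde\eta_3)$. With $\mathrm{vol}=\omega_1^2$ this basis is orthonormal of signature $(-,+,+,+)$. We have $I\omega_0=I\omega_1=0$, $I\omega_2=\omega_3$ and $I\omega_3=-\omega_2$. Right translations by $\exp(\mathbb{R}\xi^1)$ rotate the pair $(\omega_2,\omega_3)$. The exchange of the two factors, followed by such a rotation, changes the sign of $\omega_0$ and fixes $\eta,\omega_1,\omega_2,\omega_3$.

Case (a). Here $N$ is covered by $S^5$, and $\eta,\omega_1,\omega_2,\omega_3$ are the forms of its standard Sasaki--Einstein structure. The relations are those of case (b), with $\omega_0$ omitted.

Case (c). Let $\theta_1,\theta_2$ be closed invariant forms dual to a basis of the centre. Put $\eta=\frac23\eta_1$, $\kappa=\frac23\eta_2\wedge\eta_3$, $\theta=\theta_1\wedge\theta_2$ and $\mathrm{vol}=\theta\wedge\kappa$. Let
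$$
V=\mathbb{R}\theta\oplus\mathbb{R}\kappa\oplus V_0,\qquad V_0=\mathrm{span}\{\theta_a\wedge\eta_2,\ \theta_a\wedge\eta_3:\ a=1,2\}.
$$
The forms $\theta$ and $\kappa$ are null, orthogonal to $V_0$ and annihilated by $I$, and $\langle\theta,\kappa\rangle=1$. On $V_0$ we have $I^2=-1$, and $V_0$ is a Hermitian space of signature $(1,1)$.

\vskip0.2cm

{\bf Lemma 2.} {\it For a suitable choice of the bases and of the sign of $J$, we have $\alpha=\lambda\eta$ with $\lambda>0$, and $\sigma_i\in V$. Put $u=\sigma_1$, $v=\lambda\sigma_3$ and $m=|u|^2$, and let a dot denote $d/ds$, where $ds=3\,dt/\lambda$. Then $m>0$, $\lambda\sigma_2=Iu$, and
$$
\dot u=-v+\tfrac23\lambda^2\kappa,\qquad \dot v=\tfrac43\lambda^2u+I^2u, \eqno(3)
$$
$$
\langle v,\kappa\rangle=m,\qquad |v|^2=|Iu|^2=\lambda^2m,\qquad \langle u,v\rangle=\langle Iu,v\rangle=0. \eqno(4)
$$
The functions $u$ and $v$ are smooth in $t$ on the closed interval $[0,t_1]$.}

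\vskip0.2cm

{\bf Proof}. In cases (a) and (b) every invariant $1$-form is a multiple of $\eta$, and every invariant $2$-form lies in $V$. Moreover $m>0$, since the three forms $\sigma_i$ are orthogonal and have equal nonzero squares.

In case (c) write $\sigma_1=\nu\theta+\theta_1\wedge C_1+\theta_2\wedge C_2+C$, where $C_a\in{\bf su}(2)^*$ and $C\in\Lambda^2{\bf su}(2)^*$. Then
$$
3\alpha\wedge\sigma_2=d\sigma_1=-\theta_1\wedge dC_1-\theta_2\wedge dC_2 .
$$
The left-hand side is not decomposable, so $C_1$ and $C_2$ are independent. For a given $t$, rotate the basis of ${\bf su}(2)$ so that they span the same plane as $\eta_2,\eta_3$. Then $\eta_1$ divides $\alpha\wedge\sigma_2$, and hence $\alpha$ is a multiple of $\eta_1$.

The differential of any invariant $3$-form is divisible by $\theta$. So the second equation of (2) gives $C_a\wedge C=0$, that is, $\sigma_1\in V$. The kernel of $\sigma_1$ is thus spanned by $\xi^1$, and therefore $\sigma_2,\sigma_3\in V$. By the third equation of (2), the derivatives $C_a'$ lie in the span of $C_1,C_2$. Hence the same basis serves for all $t$. Changing the sign of $\theta_2$ if necessary, we get $m>0$.

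In all cases the substitution $(\omega,\Omega)\mapsto(-\omega,-\overline\Omega)$ preserves (1) and changes the sign of $\lambda$. Equations (3) and (4) follow by inserting $\alpha=\lambda\eta$ into (2) and into $\sigma_i\wedge\sigma_j=\delta_{ij}\sigma_1^2$. The components of $u$ and $v$ are values of $\omega$ and $\mathrm{Im}\,\Omega$ on Killing fields along $\gamma$, so they are smooth up to the endpoints. The Lemma is proved.

\vskip0.2cm

In case (b), equations (3) and (4) are the fundamental system of \cite{FH}. We now reduce it to three unknowns.

Consider cases (a) and (b), and let $u_i,v_i$ be the coefficients of $\omega_i$. In case (a) put $u_0=v_0=0$. By (3) and (4) the vector $(u_2,u_3)$ is nonzero and parallel to its derivative. After a constant rotation we may assume that $u_3=v_3=0$ and $u_2=p=\lambda\sqrt m$. Put
$$
x=u_0/p,\qquad y=\dot x,\qquad z=\dot p/p,\qquad D=1-x^2+y^2 .
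$$

\vskip0.2cm

{\bf Lemma 3.} {\it We have $D>0$ and
$$
\dot x=y,\qquad \dot y=-x-2zy,\qquad \dot z=-\frac{1-z^2}{3}-\frac43Q,\qquad Q=\frac{(x+zy)^2}{D}. \eqno(5)
$$
Moreover, $\lambda^2=1-z^2+Q$ and $\dot z<0$. The trajectory of (5) determines the metric on $(0,t_1)\times N$.}

\vskip0.2cm

{\bf Proof}. System (3) gives $\ddot u_0=-\frac43\lambda^2u_0$ and $\ddot p=(1-\frac43\lambda^2)p$. Hence $\ddot x+2z\dot x+x=0$ and
$$
\dot z=1-z^2-\tfrac43\lambda^2. \eqno(6)
$$
Put $w=y+zx$. In the basis $\omega_0,\omega_1,\omega_2$ we have $u=(px,u_1,p)$ and $v=(-pw,m,-pz)$. The relations $|u|^2=m$, $|v|^2=p^2$ and $\langle u,v\rangle=0$ read
$$
\frac{u_1^2}{p^2}=\lambda^{-2}+x^2-1,\qquad \frac{m^2}{p^2}=1+w^2-z^2,\qquad \frac{u_1m}{p^2}=z-xw .
$$
The product of the first two expressions is the square of the third. This gives
$$
\lambda^{-2}(1+w^2-z^2)=(z-xw)^2-(x^2-1)(1+w^2-z^2)=D .
$$
Since $1+w^2-z^2=m/\lambda^2$, we obtain $m=\lambda^4D$, and so $D>0$. The identity $1+w^2-z^2=(1-z^2)D+(x+zy)^2$ gives $\lambda^2=1-z^2+Q$. Now (6) yields the last equation of (5), and also $\dot z=-\lambda^2/3-Q<0$. The formulas above express $\lambda,m,p,u,v$ through $x,y,z$, and $dt=\lambda\,ds/3$. The Lemma is proved.

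\vskip0.2cm

In case (a) we have $x=y=0$ and $|z|<1$, and there is only one such trajectory. The round sphere has an action of this kind. Hence in case (a) the manifold $M$ is the round sphere.

For the rest of this section and in Section 3 we consider case (b). There are two types of singular orbit, which we name after their dimensions.

Type 2: $Y_0\in\mathfrak{h}$.

Type 3: $Y_0\notin\mathfrak{h}$.

The exchange of the factors replaces $(x,y,z)$ by $(-x,-y,z)$. Reversing the direction of $\gamma$ and the sign of $J$ replaces $(s,x,y,z)$ by $(-s,\pm x,\mp y,-z)$. We call the latter the {\it reversed} solution. Introduce polar coordinates by
$$
x=r\cos\varphi,\qquad y=-r\sin\varphi .
$$

\vskip0.2cm

{\bf Lemma 4.} {\it The function $r$ does not vanish. After a change of the sign of $x$, if necessary, the following expansions hold as $t\to0$.

For an orbit of type 2,
$$
\varphi=\frac\pi4+t^2+O(t^3),\qquad z=1-t^2+O(t^3),\qquad \frac1r=O(t^2).
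$$

For an orbit of type 3, with $\tau=3t/\lambda(0)$,
$$
\varphi=\frac\tau3+O(\tau^2),\qquad z=\frac1\tau+O(1),\qquad r\to1 .
$$}

{\bf Proof}. Up to constant factors, $\lambda$ is the length of the Killing field $Y_0$ along $\gamma$, and $m$ is the length of the exterior product of the four Killing fields spanning $\mathfrak{m}$. The fields from $\mathfrak{h}$, taken modulo $\mathfrak{k}$, vanish at $t=0$. Their derivatives there are linearly independent and normal to the orbit. By Lemma 1, the function $m/t^2$ is therefore smooth and positive at $t=0$. So is $\lambda/t$ for type 2, and so is $\lambda$ for type 3. Recall that $d/ds=(\lambda/3)\,d/dt$.

Type 2. The function $p/t^2$ is smooth and positive. Hence $z$ is smooth and $z(0)=\frac23\lambda'(0)>0$. Comparing the terms of order $0$, $1$ and $2$ in (6), we find $\lambda'(0)=\frac32$ and $z=1-t^2+O(t^3)$.

From $m'=v_1'=4\lambda u_1$ we get $u_1(0)>0$. Then $|u|^2=m$ gives $u_0(0)=\pm u_1(0)$, and we choose the plus sign. Thus $x>0$ and $1/x=O(t^2)$. The function $v_0=-\lambda u_0'/3$ vanishes at $t=0$ and satisfies $v_0'=4\lambda u_0$. So $v_0/u_0=3t^2+O(t^3)$, and
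$$
\tan\varphi=-y/x=z+v_0/u_0=1+2t^2+O(t^3).
$$

Type 3. The function $p/t$ is smooth and positive, so $z=1/\tau+O(1)$ and $v_2(0)\neq0$. At $t=0$ the relations $|v|^2=p^2$ and $\langle u,v\rangle=0$ give $v_0(0)=\pm v_2(0)$ and $u_0(0)=0$. Hence $x$ is smooth and $x(0)=v_0(0)/v_2(0)=\pm1$. We choose the plus sign. Then $y$ is smooth, and the equation $\dot y=-x-2zy$ forces $y(0)=0$ and $\dot y(0)=-\frac13$.

In both cases $r\neq0$ for small $t$. Since $(x,y)$ satisfies a linear system, $r\neq0$ everywhere. The Lemma is proved.


\section{Classification of the solutions with symmetry group $SU(2)\times SU(2)$}

In this section a {\it solution} is a trajectory of (5) that comes from a compact manifold $M$, normalized as in Lemma 4. In the variables $h=\ln r$, $\varphi$ and $z$ the first two equations of (5) take the form
$$
\dot h=-2z\sin^2\varphi,\qquad \dot\varphi=1-z\sin2\varphi, \eqno(7)
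$$
and
$$
Q=\frac{(\cos\varphi-z\sin\varphi)^2}{e^{-2h}-\cos2\varphi}. \eqno(8)
$$
The denominator in (8) equals $D/r^2$ and is positive.

\vskip0.2cm

{\bf Lemma 5.} {\it Along every solution, $\dot\varphi>0$.}

\vskip0.2cm

{\bf Proof}. Put $\psi=r^2\dot\varphi=x^2+y^2+2zxy$. By Lemma 4 and (7), as $t\to0$ we have $\dot\varphi=t^2+O(t^3)$ for type 2 and $\dot\varphi\to\frac13$ for type 3. So $\psi>0$ near the initial end. Applying this to the reversed solution, we get $\psi>0$ near the final end. Also $\psi>0$ wherever $xy=0$. By (5),
$$
\frac{d}{ds}(p^2\psi)=2p^2\dot z\,xy .
$$
Recall that $\dot z<0$. On a maximal interval where $xy<0$, the function $p^2\psi$ increases and is positive near the left endpoint. On a maximal interval where $xy>0$, it decreases and is positive near the right endpoint. Hence $\psi>0$ everywhere. The Lemma is proved.

\vskip0.2cm

Put $\varphi_2=\pi/4$ and $\varphi_3=0$. Suppose that a solution goes from an orbit of type $i$ to an orbit of type $j$. By Lemmas 4 and 5, the angle $\varphi$ increases from $\varphi_i$ to $(k+1)\pi-\varphi_j$, where $k\geq0$ is the number of interior zeros of $y$. We call $(i,j;k)$ the {\it class} of the solution. The reversed solution has class $(j,i;k)$ and is obtained by the substitution
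$$
(\varphi,h,z)\mapsto\big((k+1)\pi-\varphi,\ h,\ -z\big). \eqno(9)
$$

\vskip0.2cm

{\bf Lemma 6.} {\it For every solution, $k\leq1$.}

\vskip0.2cm

{\bf Proof}. Consider the Legendre polynomials $P_2=\frac12(3z^2-1)$ and $P_3=\frac12(5z^3-3z)$. Define a continuous function $\Phi$ on the whole real line by
$$
P_3=R\cos\Phi,\qquad P_2=R\sin\Phi,\qquad R>0,\qquad \Phi(+\infty)=0 .
$$
Then
$$
\frac{d\Phi}{dz}=-\frac{3(5z^4-2z^2+1)}{4R^2}<0 .
$$
The zeros of $P_2$ and $P_3$ interlace, so $\Phi(0)=3\pi/2$ and $\Phi(-z)=3\pi-\Phi(z)$. The identities
$$
(1-z^2)\frac{dP_2}{dz}=3(zP_2-P_3),\qquad (1-z^2)\frac{dP_3}{dz}=3(P_2-zP_3)
$$
give
$$
-\frac{1-z^2}{3}\,\frac{d\Phi}{dz}=1-z\sin2\Phi .
$$
Along a solution put $\Delta=\Phi(z)-\varphi$. By (5) and (7),
$$
\dot\Delta=z(\sin2\varphi-\sin2\Phi)-\frac43Q\,\frac{d\Phi}{dz}\geq-2|z|\,|\Delta| .
$$
Thus $\Delta$ remains positive once it is positive.

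At $z=1$ we have $\Phi=\pi/4$ and $d\Phi/dz=-\frac32$. As $z\to+\infty$ we have $\Phi=\frac{3}{5z}+O(z^{-3})$. By Lemma 4, near the initial end
$$
\Delta=\tfrac12t^2+O(t^3)\ \mbox{ for type 2},\qquad \Delta=\tfrac4{15}\tau+O(\tau^2)\ \mbox{ for type 3}.
$$
Hence $\Delta>0$ along the entire solution. The same holds for the reversed solution. By (9), its function $\Delta$ equals $(2-k)\pi-\Delta$. Therefore $0<\Delta<(2-k)\pi$, and $k\leq1$. The Lemma is proved.

\vskip0.2cm

{\bf Lemma 7.} {\it There is no solution of class $(2,2;0)$.}

\vskip0.2cm

{\bf Proof}. For such a solution $\varphi$ runs from $\pi/4$ to $3\pi/4$. So $y<0$ throughout, $x>0$ near the initial end, and $x<0$ near the final end. Put $U=x+zy$. By Lemma 4, $U/x=1-z\tan\varphi=-t^2+O(t^3)$ near the initial end. The ratio $U/x$ is unchanged by (9), so it is negative near the final end too. Thus $U$ passes from negative to positive values. However,
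$$
\dot U=(1-z^2+\dot z)\,y-zU .
$$
At a zero of $U$ we have $Q=0$, so $1-z^2=\lambda^2$ and $\dot U=\frac23\lambda^2y<0$. This is a contradiction. The Lemma is proved.

\vskip0.2cm

The uniqueness arguments here and in Section 4 rest on the following elementary statement.

\vskip0.2cm

{\bf Lemma 8.} {\it Let $(y_1,y_2)$ satisfy, on an open interval, a linear system with continuous matrix $(a_{ij})$, where $a_{12}\geq0$ and $a_{21}\geq0$. Suppose that $y_1y_2\geq0$ at points arbitrarily close to the left end, and that $y_1y_2\leq0$ at points arbitrarily close to the right end. Then $a_{12}y_2$ and $a_{21}y_1$ vanish identically.}

\vskip0.2cm

{\bf Proof}. Let $\chi=\exp(-\int(a_{11}+a_{22}))$. The derivative of $\chi y_1y_2$ equals $\chi(a_{12}y_2^2+a_{21}y_1^2)\geq0$. By the hypotheses, this nondecreasing function is both nonnegative and nonpositive. So it vanishes, together with its derivative. The Lemma is proved.

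\vskip0.2cm

{\bf Lemma 9.} {\it Each class contains at most one solution.}

\vskip0.2cm

{\bf Proof}. By Lemma 5 we may take $\varphi$ as the independent variable:
$$
\frac{dh}{d\varphi}=-\frac{2z\sin^2\varphi}{1-z\sin2\varphi},\qquad
\frac{dz}{d\varphi}=F(\varphi,h,z)=-\frac{1-z^2+4Q}{3(1-z\sin2\varphi)} .
$$
For fixed $\varphi$, the domain $\{e^{-2h}>\cos2\varphi,\ z\sin2\varphi<1\}$ is a product of intervals. On it $\partial F/\partial h\leq0$, by (8). The inequality is strict where $\cos\varphi\neq z\sin\varphi$.

Two solutions $(h_1,z_1)$ and $(h_2,z_2)$ of the same class are defined on the same interval of $\varphi$. The differences $y_1=h_1-h_2$ and $y_2=z_2-z_1$ satisfy
$$
\frac{dy_1}{d\varphi}=a_{12}y_2,\qquad \frac{dy_2}{d\varphi}=a_{21}y_1+a_{22}y_2,
$$
where
$$
a_{12}=\frac{2\sin^2\varphi}{(1-z_1\sin2\varphi)(1-z_2\sin2\varphi)}\geq0 .
$$
The coefficients $a_{21}\geq0$ and $a_{22}$ are the mean values of $-\partial F/\partial h$ and $\partial F/\partial z$ over the segment joining $(h_1,z_1)$ to $(h_2,z_2)$.

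We claim that $y_1y_2$ cannot be negative on an entire initial interval. Suppose that it is.

Let the initial orbit have type 3. On that interval $y_1\,dy_1/d\varphi=a_{12}y_1y_2\leq0$, so $|y_1|$ does not increase. But $y_1\to0$ at the initial end, by Lemma 4. Hence $y_1=0$ on the interval, a contradiction.

Let the initial orbit have type 2, and put $\varepsilon=\varphi-\pi/4$. By Lemma 4, we have $z=1-\varepsilon+O(\varepsilon^{3/2})$ and $e^{-2h}=O(\varepsilon^2)$ on the whole segment joining the two solutions. Uniformly on this segment, as $\varepsilon\to0$,
$$
1-z\sin2\varphi\sim\varepsilon,\qquad \cos\varphi-z\sin\varphi\sim-\frac{\varepsilon}{\sqrt2},\qquad e^{-2h}-\cos2\varphi\sim2\varepsilon .
$$
Hence $Q\sim\varepsilon/4$ and $\partial Q/\partial z\to\frac12$. It follows that $1-z^2+4Q\sim3\varepsilon$, while the derivative of this expression in $z$ tends to zero. Consequently $\partial F/\partial z\sim-1/\varepsilon$, and $a_{22}<0$ for small $\varepsilon$. Then
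$$
y_2\,\frac{dy_2}{d\varphi}=a_{21}y_1y_2+a_{22}y_2^2\leq0,
$$
so $|y_2|$ does not increase. But $y_2\to0$ at the initial end. This is again a contradiction, and the claim is proved.

The substitution (9) changes the sign of $y_1y_2$. So the claim, applied to the reversed solutions, shows that $y_1y_2$ cannot be positive on an entire final interval. By Lemma 8, $a_{12}y_2=a_{21}y_1=0$. Since $a_{12}$ has only isolated zeros, $y_2=0$, and hence $y_1$ is constant. By Lemma 4, $\cos\varphi\neq z\sin\varphi$ near the initial end. Thus $a_{21}>0$ there, and $y_1=0$. The Lemma is proved.

\vskip0.2cm

{\bf Remark}. Two of the solutions are easily written down, and they provide a check on (5). The round sphere has class $(2,3;0)$ and
$$
\lambda=\tfrac32\sin t,\qquad x=\tfrac23\cot^2t-1,\qquad z=\frac{3\cos^2t-1}{2\cos t},\qquad 0<t<\frac\pi2 .
$$
The homogeneous $S^3\times S^3$ has class $(3,3;0)$ and
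$$
\lambda=1,\qquad x=\cos\sqrt3\,t,\qquad z=\frac{\cot\sqrt3\,t}{\sqrt3},\qquad 0<t<\frac{\pi}{\sqrt3}.
$$


\section{The solutions with symmetry group $SU(2)\times T^2$}

It remains to consider case (c) of Lemma 1.

\vskip0.2cm

{\bf Lemma 10.} {\it In case (c) the manifold $M$ is isometric to the homogeneous $S^3\times S^3$.}

\vskip0.2cm

{\bf Proof}. Write $u=\nu\theta+B\kappa+A$ with $A\in V_0$. By (3) and (4) we have $v=m\theta+v_1\kappa-\dot A$ for some function $v_1$, and
$$
\dot\nu=-m,\qquad \dot m=\tfrac43\lambda^2\nu,\qquad \ddot A=(1-\tfrac43\lambda^2)A . \eqno(10)
$$
Put $q=|A|^2=\lambda^2m$. The remaining relations are $\langle IA,\dot A\rangle=0$ and
$$
2\nu B+q=m,\qquad 2mv_1+|\dot A|^2=q,\qquad \nu v_1+mB=\dot q/2 . \eqno(11)
$$
By (10) the bivector $A\wedge\dot A$ is constant. So the quantity $L=\dot q^2/4-q|\dot A|^2$ is constant. Put $n=\nu/m$ and $z=\dot q/(2q)$. Multiplying the last relation in (11) by $2\nu m$ and eliminating $B$ and $v_1$, we obtain
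$$
\lambda^{-2}=(1+nz)^2-n^2\Big(1+\frac{L}{q^2}\Big). \eqno(12)
$$

The function $\lambda$ is a constant multiple of the length of the Killing field $\xi^1$ along $\gamma$. Since $\xi^1\notin\mathfrak{h}$, it is smooth and positive on $[0,t_1]$. The volume density of the orbits is proportional to $\lambda m$. Since $\dim\mathfrak{h}=1$, the function $m$ has simple zeros at both endpoints. By (10), $\nu$ decreases from a positive value to a negative one. At either endpoint we have $q=0$ and $\dot q=\frac43\lambda^4\nu$, so that
$$
L=\tfrac49\lambda^8\nu^2>0\quad\mbox{at } t=0 \mbox{ and } t=t_1. \eqno(13)
$$
The function $n$ satisfies $\dot n=-1-\frac43\lambda^2n^2$ and has exactly one zero. By (12), $\lambda=1$ at this zero. Also by (12), the function $1+nz$ does not vanish, so it is positive.

Define the following smooth functions on $(0,t_1)$:
$$
f=\frac{1-\lambda^{-2}}{n},\qquad E=L-\frac{q^2}{3}-\frac49\lambda^6\nu^2,\qquad c=1+\frac23\lambda^2n^2 ,
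$$
$$
\beta=\frac{\dot\lambda}{\lambda}=z-\frac23\lambda^2n,\qquad \Gamma=1+nz+c=n\beta+2c>0 .
$$
Equation (12) is equivalent to $n^2E/q^2=(n\beta+c)^2-c^2/\lambda^2$, which gives
$$
\Gamma\beta=\frac{nE}{q^2}-c^2f . \eqno(14)
$$
Differentiating $E$ and $nf$ with the help of (10), we find
$$
\dot E=-\tfrac43q^2(1+2\lambda^2n^2)\,\beta,\qquad n\dot f=\frac{2\beta}{\lambda^2}-\dot nf . \eqno(15)
$$
Now substitute (14) into (15). In the first equation the coefficient of $f$ is positive. The second equation becomes
$$
\dot f=\frac{2}{\lambda^2q^2\Gamma}\,E-\frac1n\Big(\dot n+\frac{2c^2}{\lambda^2\Gamma}\Big)f .
$$
The bracket vanishes at the zero of $n$, where $\dot n=-1$, $c=\lambda=1$ and $\Gamma=2$. Thus $(E,f)$ satisfies, on the whole open interval, a linear system with smooth coefficients and positive off-diagonal entries.

Suppose that $Ef<0$ on an initial interval, on which we may assume $n>0$. By (14), $\beta$ has the sign of $E$ there. By (15), $|E|$ decreases. Hence $E(0)$ is nonzero and has the same sign as $E$ on this interval. On the other hand, (13) gives $E=\frac49\lambda^6\nu^2(\lambda^2-1)$ at $t=0$. So $f$ has the same sign as $E$ for small $t$, a contradiction.

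The substitution $s\mapsto-s$, $\nu\mapsto-\nu$ preserves (10) and (12)--(15), fixes $E$ and changes the sign of $f$. The same argument therefore shows that $Ef$ cannot be positive on an entire final interval. By Lemma 8, $f=0$, that is, $\lambda=1$.

Rescale $\theta_2$ so that $\nu=1$ at $t=0$, and put $s=3t$. Then (10) and (11) give
$$
\nu=\cos\frac{2s}{\sqrt3},\qquad q=m=\frac{2}{\sqrt3}\sin\frac{2s}{\sqrt3},\qquad B=0,\qquad \ddot A=-\frac13A .
$$
Evaluating $q$, $\dot q$ and $\ddot q$ at $s=0$, we find that there
$$
|A|^2=|\dot A|^2=0,\qquad \langle A,\dot A\rangle=\tfrac23,\qquad \langle IA,\dot A\rangle=0 .
$$
So $A(0),\dot A(0)$ form a basis of the Hermitian space $V_0$ with a prescribed Gram matrix. Any two such bases are related by an element of $U(1,1)=U(1)\cdot SL(2,\mathbb{R})$. This group acts through automorphisms of $\mathfrak{g}$ that fix $\eta$, $\kappa$ and $\theta$: the first factor rotates $(\eta_2,\eta_3)$, and the second acts on $(\theta_1,\theta_2)$.

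Consequently all manifolds of case (c) contain isometric open sets, and so they are isometric. One of them is the homogeneous $S^3\times S^3=SU(2)^3/\mathrm{diag}\,SU(2)$, with the action of $SU(2)\times U(1)\times U(1)$. The Lemma is proved.

\vskip0.2cm

{\bf Proof of the Theorem}. Suppose that $M$ is not the round sphere. Then the cone $\overline M$ has holonomy group $G_2$ \cite{Bar}, and $\Psi$ is its only parallel $3$-form up to a factor. Hence the identity component $G$ of the isometry group of $M$ preserves $(\omega,\Omega)$. If $G$ is transitive, Butruille's theorem applies. Otherwise we are in one of the cases of Lemma 1. Case (a) gives only the round sphere, and case (c) is settled by Lemma 10.

Consider case (b). By Lemmas 6 and 7, after reversal if necessary, the solution belongs to one of the five classes
$$
(2,3;0),\qquad (3,3;0),\qquad (2,2;1),\qquad (2,3;1),\qquad (3,3;1).
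$$
By Lemmas 9 and 3, the class determines $M$ locally, and hence up to isometry. So at most five manifolds admit an action of type (b).

Five pairwise non-isometric manifolds with such an action are known. They are the round $S^6$ with the group $SO(4)\subset G_2$, the homogeneous $\mathbb{C}P^3$ with $Sp(1)\times Sp(1)\subset Sp(2)$, the homogeneous $S^3\times S^3$ with $\{(a,b,b)\}\subset SU(2)^3$, and the two inhomogeneous examples of \cite{FH}. Therefore $M$ is one of them. The last assertions of the Theorem follow from the diffeomorphism types of the six manifolds. The Theorem is proved.

\vskip0.2cm

{\bf Proof of the Corollary}. The cone over the round sphere is flat, and the cones over the other five manifolds have holonomy group $G_2$. This proves the first statement.

Let $X$ be asymptotically conical. This means that its rescaled $G_2$-structures converge smoothly, on the annulus $\{1<\rho<2\}$, to the cone over a compact connected nearly K\"ahler manifold $M'$. Fix a point of the annulus. For each rescaled metric choose five Killing fields of the given group whose $1$-jets at this point are orthonormal. The $1$-jet of a Killing field satisfies a linear differential equation along every curve, with coefficients given by the curvature. So a subsequence of these fields converges to five independent Killing fields on the annulus of the cone.

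The group preserves the distance to a fixed orbit in $X$, and after rescaling this distance converges to $\rho$. Hence the limit fields preserve $\rho$ and are Killing fields of $M'$. It remains to apply the Theorem to the universal cover of $M'$. The Corollary is proved.


\end{document}
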